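\documentclass[11pt]{amsart}
\usepackage{a4,amssymb}

\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\sset{\mathbb{S}}
\newcommand\p{\varphi}
\newcommand\F{\mathcal F}
\newcommand\HH{\mathcal H}
\def\Om{{\Omega}}
\def\eps{\varepsilon}
\def\1{{\bf 1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Isoperimetric towers in convex domains of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We minimize the anisotropic total variation among integer-valued functions of given mass in a convex domain of $\R^n$. For every dimension and every norm, minimizers have at most two nonzero levels, apart from a degenerate case which is impossible in strictly convex domains. In $\R^3$ all levels are convex: we show that the isoperimetric subsets of a three-dimensional convex body are convex and unique up to translations.
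\end{abstract}

\maketitle

\section{Introduction}

A facet of a growing crystal collects new material in monomolecular layers, stacked one upon another. At the macroscopic scale a stack is described by its integer height $u$, and its energy is the surface tension of the edges of the layers (see \cite{IS} for the statistical mechanics). This led Novaga, Sobolevski and Stepanov \cite{NSS} to the problem
\begin{equation}\label{varpb}
\min\Big\{\int_{\R^n}\p^*(Du)\colon u\in BV(\R^n;\N),\ u=0\text{ outside }\Om,\ \int_\Om u\,dx=m\Big\},
\end{equation}
where $\Om\subset\R^n$ is open and $\p^*$ is a norm. They solved it for $n=2$ and $\Om$ convex. A minimizer is then a tower of identical convex layers, possibly topped by a Wulff ball. The only exception is a degenerate case, which requires $\partial\Om$ to contain segments.

Their proof starts from an explicit description of the \emph{isoperimetric sets} of $\Om$, that is, the subsets of given volume and least perimeter. This description is special to the plane, where it also gives the shape of the isoperimetric profile \cite{SZ,LS}. For $n\ge3$ it has been an open problem whether these sets are convex, even for the Euclidean norm. Convexity was proved by Stredulinsky and Ziemer \cite{SZ} when an inscribed ball touches $\partial\Om$ along an equator, and by Rosales \cite{Ros} for bodies of revolution. For general convex bodies it is known when the volume is at least that of the Cheeger set; see \cite{ACC,AC}, and \cite{CCMN} for anisotropic results. The same threshold appears in the recent work \cite{BDG} on the related problem of Almgren for drops in a convex potential. These results do not suffice for \eqref{varpb}, since the layers of a tower may be smaller than the Cheeger set.

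The purpose of this paper is to remove the restriction $n=2$. No smoothness or strict convexity of the norm is assumed. We show that the isoperimetric profile of a convex domain is first strictly concave, then affine, then strictly convex, the last two ranges being possibly empty (Theorem~\ref{th_profile}). The strictly convex range starts below the volume of the Cheeger set, and in it the isoperimetric sets are unique, convex and nested. The affine range is absent if $\Om$ is strictly convex (Proposition~\ref{prop_strict}). Our main result, Theorem~\ref{th_main}, follows: outside the affine range, a minimizer of \eqref{varpb} consists of identical convex layers and at most one further layer on top.

For $n=3$ we settle the convexity problem for all volumes (Theorem~\ref{th_3d}), so that every layer of every minimizer is convex. For $n\ge4$ we do not prove the convexity of an exceptional top layer, nor of the layers in the degenerate case. The last section contains an example.

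The basic tool is that an upper bound on the mean curvature survives Minkowski combinations of sets, convex or not. For convex bodies and the Euclidean norm this is due to Alter and Caselles \cite{AC}; see also \cite{GPS}. We prove it by applying the concavity maximum principle of \cite{Kor,ALL} to the resolvent equation used in \cite{CC}. The resulting deformation of one set into another is a finite version of the two-point function argument of De Philippis and Goldman \cite{DG,BDG}. In $\R^3$ we also need an anisotropic form of Topping's recent inequality between total mean curvature and mean width \cite{Top}.

\section{Notation and preliminary results}

Throughout, $n\ge2$ and $\Om\subset\R^n$ is nonempty, bounded, open and convex. We let $\p$ be the norm dual to $\p^*$, and $W:=\{\p\le1\}$ be the Wulff shape. The support function of a compact set $L$ is $h_L$, so that $h_W=\p^*$. For a convex body $L$ we set
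\[
P_L(E):=\int_{\partial^*E}h_L(\nu^E)\,d\HH^{n-1},\qquad P:=P_W,\qquad \F_\lambda(E):=P(E)-\lambda|E|.
\]
The perimeter $P_L$ does not change when $L$ is translated. It is lower semicontinuous, it does not increase under intersection with a convex set, and it is submodular: $P_L(E\cup F)+P_L(E\cap F)\le P_L(E)+P_L(F)$. We refer to \cite{Mag} for sets of finite perimeter.

We use the following facts from \cite{Sch}. The mixed area measures $S(K_1,\dots,K_{n-1})$ on $\sset^{n-1}$ are multilinear and weakly continuous, and $\int h_{K_0}\,dS(K_1,\dots,K_{n-1})$ is symmetric in all $n$ bodies. With $S_K:=S(K,\dots,K)$ one has $n|K|=\int h_K\,dS_K$ and $P(K)=\int\p^*\,dS_K$. Minkowski's inequality states that
\begin{equation}\label{mink}
\int h_L\,dS_K\ge n|L|^{1/n}|K|^{(n-1)/n},
\end{equation}
with equality only for homothetic bodies. A measure $\mu\ge0$ on the sphere is \emph{centered} if $\int\nu\,d\mu(\nu)=0$. A centered measure which is not concentrated on a great subsphere is the area measure of a convex body. This body is unique up to translations and depends continuously on the measure.

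For a convex body $K$ we put
\[
\mu^\lambda_K:=\lambda S_K-(n-1)S(K,\dots,K,W).
\]
By multilinearity,
\begin{equation}\label{firstvar}
\frac{d}{d\eps}\Big|_{0^+}\F_\lambda\big((1-\eps)K+\eps L\big)=\int(h_K-h_L)\,d\mu_K^\lambda .
\end{equation}
For a continuous $\psi\ge0$ on the sphere, let
\[
K^\psi:=\{x\colon x\cdot\nu\le h_K(\nu)-\psi(\nu)\text{ for all }\nu\}.
\]
The set $K\setminus K^{\eps\psi}$ lies within $O(\eps)$ of $\partial K$, and Aleksandrov's lemma gives $|K\setminus K^{\eps\psi}|=\eps\int\psi\,dS_K+o(\eps)$.

\begin{lemma}\label{lm_cut}
Let $\lambda>0$, and let $L_\eps\subset K^{\eps\psi}$ be convex bodies with $|K\setminus L_\eps|\le\eps\int\psi\,dS_K+o(\eps)$. Then
\[
\F_\lambda(L_\eps)\le\F_\lambda(K)+\eps\int\psi\,d\mu^\lambda_K+o(\eps).
\]
\end{lemma}

\begin{proof}
The difference $P(K)-P(L_\eps)$ is the integral of $h_K-h_{L_\eps}\ge\eps\psi$ against the sum of the $n-1$ measures $S(K,\dots,K,L_\eps,\dots,L_\eps,W)$. Each of them tends to $S(K,\dots,K,W)$.
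\end{proof}

\section{Sets of bounded curvature}

A nonempty compact set $E$ is called \emph{thick} if its interior $E^\circ$ has positive upper density at every point of $E$. Then $E$ is the closure of $E^\circ$, and $|\partial E|=0$ by the Lebesgue density theorem. Convex bodies are thick, and so are finite unions and Minkowski combinations of thick sets. We write $d_E:=\dist(\cdot,E^c)$.

\begin{definition}
Given a Lipschitz function $g$ on $\R^n$, a bounded set $E$ is \emph{$g$-minimal} if
\begin{equation}\label{gmin}
P(E\cup F)\le P(F)+\int_{E\setminus F}g\,dx\qquad\text{for all bounded }F.
\end{equation}
For $E$ thick, $\kappa(E)\in[0,\infty]$ is the infimum of those $\lambda\ge0$ for which $E$ is $(\lambda+Ld_E)$-minimal with some $L\ge0$.
\end{definition}

The number $\kappa(E)$ is a weak substitute for the maximum of the mean curvature. By submodularity it suffices to check \eqref{gmin} for $F\subset E$. A bounded countable union of $g$-minimal sets is $g$-minimal. The divergence theorem, applied to the field $x/c$, shows that a convex body $cL$ is $(n/c)$-minimal for the perimeter $P_L$. Taking unions of translates, we get
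\begin{equation}\label{rolling}
P_L(E\cup F)\le P_L(F)+\frac nc\,|E\setminus F|\qquad\text{if $E=N+cL$ with $N$ compact.}
\end{equation}

\begin{lemma}\label{lm_sum}
Let $E_i$ be thick and $g_i$-minimal, $i=0,1$, and let $t\in[0,1]$. Suppose that $g$ is Lipschitz and that
\[
g((1-t)x+ty)\ge(1-t)g_0(x)+tg_1(y)\qquad\text{for }x\in E_0,\ y\in E_1.
\]
Then $E_t:=(1-t)E_0+tE_1$ is $g$-minimal.
\end{lemma}

\begin{proof}
We may assume that $0<t<1$.

{\sc Step 1.} Let $f$ be Lipschitz and equal to a constant $-N<0$ outside a compact set. Let $\Psi_\eps:=\p^**\rho_\eps+\eps|\cdot|^2/2$, where $\rho_\eps$ is an even mollifier, and let $w_\eps\in-N+H^1(\R^n)$ solve
\begin{equation}\label{resolvent}
w_\eps-\dive\nabla\Psi_\eps(\nabla w_\eps)=f.
\end{equation}
By comparison, $\min f\le w_\eps\le\max f$, and $w_\eps$ has the Lipschitz constant of $f$. Moreover $\|w_\eps+N\|_2\le\|f+N\|_2$, so $w_\eps\to-N$ at infinity. By elliptic regularity $w_\eps\in C^2$. Along a subsequence, $w_\eps\to w$ locally uniformly and $\nabla\Psi_\eps(\nabla w_\eps)\to z$ weakly$^*$, with $z\in W$ a.e.\ and $w-\dive z=f$. Hence, for every bounded $F$,
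\begin{equation}\label{calib}
P(F)\ge\int_F(f-w)\,dx.
\end{equation}

Test \eqref{resolvent} with $(w_\eps-s)_+$, where $s>-N$. We have $\nabla\Psi_\eps(\xi)\cdot\xi\ge\p^*(\xi)-C\eps$, and the measure of $\{w_\eps>s\}$ is uniformly bounded. Lower semicontinuity and Fatou's lemma thus give
\[
\int\p^*(\nabla(w-s)_+)\,dx\le\int(f-w)(w-s)_+\,dx.
\]
By the coarea formula, \eqref{calib} is an equality for $F=\{w>s\}$ and a.e.\ $s>-N$. Letting $s\uparrow0$, it is an equality for the compact set $G:=\{w\ge0\}$.

Therefore $G$ minimizes $P(F)-\int_Ff$, the minimum equals $-\int w_+$, and every minimizer is contained in $G$ up to a null set. If $E$ is thick and $f$-minimal, then $E\cup G$ is a minimizer by \eqref{gmin}, and so $E\subset G$.

{\sc Step 2.} Let $L$ be a Lipschitz constant for $g,g_0,g_1$. For large $M$ and $N$ set
\[
f:=\max\{g-M\dist(\cdot,E_t),-M\},\qquad f_i:=\max\{g_i-(M+2L)\dist(\cdot,E_i),-N\}.
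\]
We take $N$ so large that $N\min\{t,1-t\}\ge M+\max_i\max(f_i)_+$. Then
\begin{equation}\label{fconc}
f((1-t)x+ty)\ge(1-t)f_0(x)+tf_1(y)\qquad\text{for all }x,y\in\R^n.
\end{equation}
Indeed, if $f_0(x)$ or $f_1(y)$ equals $-N$, the right-hand side is at most $-M$. Otherwise we apply the hypothesis at points of $E_0$ and $E_1$ nearest to $x$ and $y$.

Let $w,w_0,w_1$ solve \eqref{resolvent} with data $f,f_0,f_1$ and the same $\eps$. Consider
\[
\Phi(x,y):=(1-t)w_0(x)+tw_1(y)-w((1-t)x+ty).
\]
By the choice of $N$, $\limsup\Phi\le0$ at infinity. At a positive maximum of $\Phi$ the three gradients coincide. Moving $x$ and $y$ by the same vector gives $(1-t)D^2w_0+tD^2w_1\le D^2w$ there. The three equations and \eqref{fconc} then give $\Phi\le0$, a contradiction.

Thus $\Phi\le0$ everywhere. Letting $\eps\to0$ and using Step~1 for $f_0$ and $f_1$, we find that $E_t$ is contained in the minimizer $G=G_M$ associated with $f$.

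{\sc Step 3.} For $F\subset E_t$, the minimality of $G_M$ gives
\[
P(G_M)\le P(F)+\int_{E_t\setminus F}g\,dx+\int_{G_M\setminus E_t}f\,dx.
\]
As $M\to\infty$, the function $f$ stays bounded above and tends to $-\infty$ uniformly outside any neighbourhood of $E_t$. So the last integral has nonpositive upper limit, and the choice $F=\emptyset$ shows that $|G_M\setminus E_t|\to0$. We conclude by lower semicontinuity.
\end{proof}

\begin{corollary}\label{cor_kappa}
For thick sets $A,B$, a compact convex set $Q$ and $0<t<1$, one has
\begin{gather*}
\kappa((1-t)A+tB)\le(1-t)\kappa(A)+t\kappa(B),\qquad \kappa(A\cup B)\le\max\{\kappa(A),\kappa(B)\},\\
\kappa(\conv A)\le\kappa(A),\qquad\kappa(A+Q)\le\kappa(A).
\end{gather*}
\end{corollary}

\begin{proof}
The first inequality follows from Lemma~\ref{lm_sum} and the elementary estimate
\begin{equation}\label{depth}
d_{(1-t)A+tB}((1-t)x+ty)\ge(1-t)d_A(x)+td_B(y),\qquad x\in A,\ y\in B.
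\end{equation}
The constant $L$ does not increase in this step. The others follow by taking unions. For the third, note that the iterates of $A\mapsto(A+A)/2$ increase and cover the interior of $\conv A$.
\end{proof}

\begin{lemma}\label{lm_sweep}
Let $A,B$ be thick, with $\kappa(A)$ and $\kappa(B)$ finite. Set $A_s:=(1-s)A+sB$ and $U_t:=\bigcup_{0\le s\le t}A_s$. Then $|U_t|$ is continuous on $[0,1]$, and
\[
P(U_t)\le P(A)+\int_0^t\big((1-s)\kappa(A)+s\kappa(B)\big)\,d|U_s|.
\]
\end{lemma}

\begin{proof}
The open set $\bigcup_{s\le t}((1-s)A^\circ+sB^\circ)$ has positive upper density at each point of $U_t$, hence full measure in $U_t$. So, for $t>0$, almost every point of $U_t$ lies in $A_s$ for all $s$ in some subinterval of $[0,t]$. This gives the left continuity of $|U_t|$. Right continuity follows from compactness.

Let $A$ be $(\alpha+Ld_A)$-minimal and $B$ be $(\beta+Ld_B)$-minimal. Put $\lambda_s:=(1-s)\alpha+s\beta$ and $\delta:=t/k$, and let $D$ be the diameter of $A\cup B$. By \eqref{depth} at time $s-\delta$,
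\[
(1-s)d_A(x)+sd_B(y)\le d_{A_{s-\delta}}((1-s)x+sy)+2\delta D.
\]
By Lemma~\ref{lm_sum}, $A_s$ is therefore $(\lambda_s+Ld_{A_{s-\delta}}+2L\delta D)$-minimal. The distance term vanishes outside $A_{s-\delta}$, so the sets $V_j:=A\cup A_\delta\cup\dots\cup A_{j\delta}$ satisfy
\[
P(V_j)\le P(V_{j-1})+(\lambda_{j\delta}+2L\delta D)\,|V_j\setminus V_{j-1}|.
\]
By the first paragraph, $V_{\lfloor s/\delta\rfloor}\to U_s$ in measure as $k\to\infty$, for each $s\le t$. Summing by parts and passing to the limit, we get $P(U_t)\le P(A)+\int_0^t\lambda_s\,d|U_s|$. Now let $\alpha\downarrow\kappa(A)$ and $\beta\downarrow\kappa(B)$.
\end{proof}

\begin{lemma}\label{lm_convex}
Let $K$ be a convex body and let $\lambda>0$ satisfy $\kappa(K)\le\lambda$. Then $\mu_K^\lambda\ge0$, and $K=K'+\lambda^{-1}W$ for some compact convex set $K'$.
\end{lemma}

\begin{proof}
Since $d_K=O(\eps)$ on $K\setminus K^{\eps\psi}$, we have $\F_\lambda(K^{\eps\psi})\ge\F_\lambda(K)-o(\eps)$. By Lemma~\ref{lm_cut}, $\int\psi\,d\mu_K^\lambda\ge0$ for all continuous $\psi\ge0$.

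Let $\Pi$ be a two-dimensional subspace and $Q$ a unit cube in $\Pi^\perp$. By Corollary~\ref{cor_kappa}, $\mu^\lambda_{K+TQ}\ge0$ for all $T>0$. The coefficient of $T^{n-2}$ gives
\[
\lambda S(K,Q,\dots,Q)\ge S(W,Q,\dots,Q).
\]
Up to a common factor, these two area measures are the measures $h''+h$ of the projections of $K$ and $W$ on $\Pi$. Hence $\lambda h_K-\p^*$ is convex on every $\Pi$, and so it is a support function.
\end{proof}

\section{The convex case in arbitrary dimension}

\subsection{Isoperimetric sets}

Consider the profile
\[
I(v):=\min\{P(E)\colon E\subset\bar\Om,\ |E|=v\},\qquad 0\le v\le|\Om|,
\]
whose minimizers are the isoperimetric sets. It is lower semicontinuous. It is strictly increasing, as one sees by shrinking a set towards a point of $\Om$. For small $v$ it equals $n|W|^{1/n}v^{(n-1)/n}$, by the Wulff inequality. We set
\begin{gather*}
I'_-(v):=\limsup_{s\uparrow v}\frac{I(v)-I(s)}{v-s},\\
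\ell(v):=\inf\{\kappa(B)\colon B\subset\bar\Om\text{ thick},\ |B|\ge v\}.
\end{gather*}

\begin{lemma}\label{lm_iso}
If $I'_-(v)<\infty$, then every isoperimetric set $E$ of volume $v$ has a thick representative, and $\kappa(E)\le I'_-(v)$. In particular $\ell\le I'_-$.
\end{lemma}

\begin{proof}
There is a $\Lambda$ such that $I(s)\ge I(v)-\Lambda(v-s)_+$ for all $s$. For every $F\subset\R^n$ we then have
\[
P(F)\ge P(F\cap\Om)\ge P(E)-\Lambda|E\setminus F|.
\]
So $E$ is an almost minimizer of $P$ in $\R^n$. It satisfies the usual two-sided density estimates (see \cite[Chapter~21]{Mag}; the proof applies to any norm), and its closed representative is thick.

Given $\lambda>I'_-(v)$, there is a $\delta>0$ such that $P(E)\le P(F)+\lambda|E\setminus F|$ whenever $F\subset E$ and $|E\setminus F|\le\delta$. If $|E\setminus F|>\delta$, then $\int_{E\setminus F}d_E\ge c(\delta)>0$, because $|\partial E|=0$. Thus $E$ is $(\lambda+Ld_E)$-minimal with $L=P(E)/c(\delta)$.
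\end{proof}

\begin{lemma}\label{lm_decr}
Let $0<v<v'<|\Om|$. If $\lambda$ is a real number with $I'_-(v)\le\lambda$ and $\ell(v')<\lambda$, then $J(s):=I(s)-\lambda s$ is strictly decreasing on $[v,v']$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm_sweep} to an isoperimetric set $A$ of volume $v$ and to a thick $B\subset\bar\Om$ with $|B|\ge v'$ and $\kappa(B)<\lambda$. The sets $U_t$ lie in $\bar\Om$ and take all volumes in $[v,v']$. The integrand is less than $\lambda$ at all positive times. Hence $J(s)<J(v)$ for $s\in(v,v']$.

Now let $v\le p<q\le v'$, and let $p'$ minimize $J$ on $[v,p]$. Then $I'_-(p')\le\lambda$, so the first part gives $J(q)<J(p')\le J(p)$.
\end{proof}

\begin{theorem}\label{th_profile}
There exist $0<a\le b\le|\Om|$ with the following properties.
\begin{enumerate}
\item[(i)] $I$ is continuous, concave on $[0,b]$ and convex on $[a,|\Om|]$. It is strictly concave on $[0,a]$, strictly convex on $[b,|\Om|]$, and of class $C^1$ on $(a,|\Om|)$. At $a$ it can only have a concave corner.
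\item[(ii)] For $v>b$ there is exactly one isoperimetric set $K_v$ of volume $v$. It is convex and increases with $v$. The same holds for $v=b$, unless $a=b<|\Om|$ and $I$ has a corner there.
\item[(iii)] If $a<b$, then $K_b$ contains all isoperimetric sets with volume in $(a,b)$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $v$ minimizes $I(s)-\lambda s$, then $\ell(v)\le I'_-(v)\le\lambda$. Such minimizers tend to $|\Om|$ as $\lambda\to\infty$, so the nondecreasing function $\ell$ is finite on $(0,|\Om|)$. By Corollary~\ref{cor_kappa} and the Brunn--Minkowski inequality, $\ell$ is a convex function of $v^{1/n}$. Hence it is continuous on $(0,|\Om|)$, and for some $b_0\in[0,|\Om|]$ it is constant on $(0,b_0)$ and strictly increasing on $(b_0,|\Om|)$.

Lemmas~\ref{lm_iso} and~\ref{lm_decr} give
\begin{equation}\label{key}
\ell(v')\le I'_-(v')\le\max\{I'_-(v),\ell(v')\}\qquad\text{for }0<v<v'<|\Om|.
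\end{equation}
Since $I'_-$ is finite near $0$, Lemma~\ref{lm_decr} also shows that $I$ is locally Lipschitz on $(0,|\Om|)$. It is continuous at $|\Om|$, being increasing and lower semicontinuous.

Let $a$ be the infimum of the $v\in(0,|\Om|)$ with $I'_-(v)=\ell(v)$, and let $a:=|\Om|$ if there are none. We have $a>0$, because $I'_-(0+)=\infty$. By \eqref{key}, $I'=\ell$ on $(a,|\Om|)$, while $I'_-$ is nonincreasing on $(0,a)$. On a subinterval of $(0,a)$ the profile cannot be affine, for its slope would exceed $\ell$, in contradiction with Lemma~\ref{lm_decr}. If $a<|\Om|$, then $I'_-(a)\ge\ell(a)=I'_+(a)$. This proves (i), with $b:=\max\{a,b_0\}$.

For $v=|\Om|$ the claims about $K_v=\bar\Om$ are trivial. Let $b\le v<|\Om|$ with $I'_-(v)=\ell(v)$, and let $E$ be isoperimetric of volume $v$. If $B\subset\bar\Om$ is thick and $\kappa(B)\le\ell(v)$, then $\kappa(E\cup B)\le\ell(v)$. Since $\ell(s)>\ell(v)$ for $s>v$, this forces $|E\cup B|\le v$, that is, $B\subset E$. We may take for $B$ the set $\conv E$, or any isoperimetric set with volume in $(a,v]$. This gives (ii) and (iii).
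\end{proof}

By (i), $I(v)/v$ is strictly decreasing on $(0,b]$. In particular,
\begin{equation}\label{subadd}
I(v'+v'')<I(v')+I(v'')\qquad\text{if }v',v''>0\text{ and }v'+v''\le b.
\end{equation}

\begin{remark}
If $b<|\Om|$, then $I'_+(b)\le I'_-(b)<I(b)/b$. So $I(v)/v$ attains its minimum at a single point, which is strictly larger than $b$. Thus for every norm the Cheeger set of $\Om$ is unique and convex, and (ii) reaches strictly below its volume unless $b=|\Om|$.
\end{remark}

\subsection{Strictly convex domains}

\begin{proposition}\label{prop_strict}
If $\partial\Om$ contains no segment, then $a=b$.
\end{proposition}

\begin{proof}
Suppose that $a<b$. Let $\lambda>0$ be the slope of $I$ on $[a,b]$, and write $\F:=\F_\lambda$ and $K:=K_b$. Every subset of $\bar\Om$ of volume at least $a$ has $\F\ge\F_0:=\F(K)$. We shall violate this bound by shrinking a smaller minimizer and then pushing it back out to $\partial\Om$ along the contact set.

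{\sc Step 1: the contact set.} Let $A_0$ be isoperimetric with volume in $(a,b)$, and let $C:=\conv A_0\subset K$. The three sets $A_0,C,K$ have $\kappa\le\lambda$. In Lemma~\ref{lm_sweep} one has $U_t=A_t$ whenever $B$ is convex and contains $A$. Applying that lemma to the pairs $(A_0,C)$, $(C,K)$ and $(A_0,K)$, we find that $\F=\F_0$ on all their Minkowski combinations. Fix $t\in(0,1)$ such that $A:=(1-t)A_0+tK$ has $|A|<b$.

By Lemma~\ref{lm_convex}, $\mu:=\mu_K^\lambda\ge0$. By \eqref{firstvar}, $\int(h_K-h_C)\,d\mu=0$ and $\int(h_K-h_{\bar\Om})\,d\mu\ge0$. So $\mu$ is concentrated on the closed set $Z:=\{h_C=h_{\bar\Om}\}$.

Let $\Sigma$ be the compact set of points of $\partial K$ having a normal in $Z$. For $\nu\in Z$ the supporting hyperplane meets $\bar\Om$ in a single point, and this point lies in $A_0$. Hence $\Sigma\subset A_0$, and
\begin{equation}\label{contact}
(1-t)\Sigma+tK\subset A.
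\end{equation}

Place the origin inside $K$ and let $\|\cdot\|$ be the gauge of $K$. Write $K=K'+rW$ with $r=1/(2\lambda)$, so that $K'$ is a convex body. Choose a closed neighbourhood $Z'$ of $Z$ for which $\eta:=S_K(Z'\setminus Z)$ is small. Choose a continuous $\psi$ with $0\le\psi\le h_K$, which vanishes near $Z$ and equals $h_K$ outside $Z'$. Put $\theta:=t/4$ and $\delta:=\theta\eps$, and let $\eps\to0$. The constants $c$ below do not depend on $\eta$ or $\eps$. A point of $\partial K$ is called regular if it has a unique normal; almost every point is regular.

{\sc Step 2: a competitor for $K$.} The convex body $G:=\frac12K+\frac12K^{2\delta\psi}$ satisfies $(1-\delta)K\subset G\subset K^{\delta\psi}$. The Brunn--Minkowski inequality gives $|K\setminus G|\le\delta\int\psi\,dS_K+o(\eps)$. Since $\int\psi\,d\mu=0$, Lemma~\ref{lm_cut} yields $\F(G)\le\F_0+o(\eps)$. Set
\[
\Gamma:=\bigcup_{p\in\Sigma}\conv\big(\{p\}\cup(1-\eps)K\big),\qquad Y:=(1-\delta)K\cup(\Gamma\cap G)\subset G.
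\]
We claim that
\begin{equation}\label{FY}
\F(Y)\le\F_0+c\eta\eps+o(\eps).
\end{equation}

Both $Y$ and $G$ are unions of convex sets containing $(1-\eps)K$. So their boundaries are uniformly Lipschitz radial graphs over $\partial K$. Let $x\in\partial K$ be regular. If $x\in\Sigma$, both graphs pass through $x$ when $\eps$ is small. If the normal at $x$ is not in $Z'$, both pass through $(1-\delta)x$. Thus the graphs agree outside a set of area at most $c\eta+o(1)$, and $|G\setminus Y|\le c\eta\eps+o(\eps)$.

Next we use $rP=P_K-P_{K'}$ and the identity
\[
P_K(E)=n|E|+\int_{\partial^*E}\big(h_K(\nu^E)-x\cdot\nu^E\big)\,d\HH^{n-1}.
\]
On $\partial G$ the integrand is nonnegative. On $\partial Y$ it is at most $\eps h_K$, because each tangent plane supports a convex set containing $(1-\eps)K$. Hence $P_K(Y)\le P_K(G)+c\eta\eps+o(\eps)$. Since $G$ is a union of translates of $K'/2$, \eqref{rolling} gives $P_{K'}(G)\le P_{K'}(Y)+2n|G\setminus Y|$. These estimates prove \eqref{FY}.

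{\sc Step 3: filling $A$ near the contact set.} Let
\[
N:=\{x\in\partial K\colon(1-\delta)x\in\Gamma\},\qquad T:=(1-\theta)N+\theta K\subset K.
\]
We claim that $|T\setminus A|=o(\eps)$.

If $x\in N$, then $(1-\delta)x=(1-\sigma)p+\sigma(1-\eps)y$ for some $p\in\Sigma$, $y\in K$ and $\sigma\in[0,1]$. Taking gauges gives $\sigma\le\theta$. It follows that every $\zeta\in T$ lies within $c\eps$ of a point
\[
\zeta'=(1-t/2)p+(t/2)y,\qquad p\in\Sigma,\ y\in K.
\]
The point $y':=(p+y)/2$ satisfies $\zeta'=(1-t)p+ty'$. It is a convex combination of $\zeta'$ and $y$ with weight at least $1/2$ on $\zeta'$, so $1-\|y'\|\ge(1-\|\zeta'\|)/2$. If $\zeta\notin A$, then \eqref{contact} forces $1-\|y'\|\le c\eps$. Therefore $T\setminus A\subset\{1-c\eps\le\|\cdot\|\le1\}$.

By dominated convergence, it remains to show that for each regular $x\in\partial K$ the segment $\{sx\colon1-c\eps\le s\le1\}$ misses $T\setminus A$ when $\eps$ is small. If $x\notin(1-t/2)\Sigma+(t/2)K$, the segment eventually misses $T$. Otherwise $x=(1-t)p+ty'$ with $y'=(p+y)/2$ as above. Either $p=y=x$, or $x$ and $y'$ are both interior to the segment $[p,y]\subset\partial K$. In both cases $y'$ is regular and has the same normal as $x$. So $(1-t)p+tK\subset A$ contains $sx$ for all $s\le1$ close to $1$. The claim follows.

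Since $T$ is a union of translates of $\theta rW$, \eqref{rolling} shows that $A':=A\cup T$ satisfies
\[
\F(A')\le\F_0+o(\eps),\qquad|A'|=|A|+o(\eps).
\]

{\sc Step 4: conclusion.} Let $Q:=Y\setminus(1-\delta)K$ and $B:=(1-\delta)A'\cup Q\subset K$. The common boundary of $Q$ and $(1-\delta)K$ lies in $(1-\delta)N$. The set $A'\subset K$ has density $1/2$ at each regular $x\in N$, as it contains $(1-\theta)x+\theta K$. So, up to a null set, that common boundary also lies in the reduced boundary of $(1-\delta)A'$. Consequently
\[
\F(B)-\F((1-\delta)A')\le\F(Y)-\F((1-\delta)K).
\]
By scaling, $\F((1-\delta)E)=\F(E)+\delta\big(\lambda|E|-(n-1)\F(E)\big)+O(\delta^2)$. With \eqref{FY} we obtain
\[
\F(B)\le\F_0-\theta\eps\lambda\,(|K|-|A|)+c\eta\eps+o(\eps).
\]
If $\eta$ and then $\eps$ are small, we have $\F(B)<\F_0$ and $|B|>a$, a contradiction.
\end{proof}

\subsection{Isoperimetric towers}

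Problem~\eqref{varpb} has a minimizer $u$ by the direct method \cite{NSS}. We write $E_j:=\{u\ge j\}$ for its levels. The numbers $a,b$ and the convex bodies $K_v$ are those of Theorem~\ref{th_profile}.

\begin{theorem}\label{th_main}
Let $n\ge2$, let $\p$ be any norm, and let $\Om\subset\R^n$ be bounded, open and convex. Let $u$ minimize \eqref{varpb} with $m>0$. Then $k:=\|u\|_\infty$ is finite, every $E_j$ is isoperimetric, and one of the following cases holds.
\begin{enumerate}
\item[a)] $k=1$.
\item[b)] $u=k\,\1_{K_v}$, with $v=m/k\ge b$.
\item[c)] $u=(k-1)\1_{K_v}+\1_{E_k}$, where $|E_k|<a$ and either $v>b$ or $v=|\Om|$. If $v<|\Om|$, then $I'(|E_k|)=I'(v)$.
\item[d)] $a<b$, and $|E_j|\in[a,b]$ for all $j\le k$.
\end{enumerate}
Case d) does not occur if $\Om$ is strictly convex. Outside case d), $u$ has at most two distinct nonzero level sets, and $E_j$ is convex for all $j<k$.
\end{theorem}

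\begin{proof}
The energy of $u$ is $\sum_jP(E_j)$. For arbitrary sets $F_j\subset\Om$, nested or not, the energy of $\sum_j\1_{F_j}$ is at most $\sum_jP(F_j)$. Hence each $E_j$ is isoperimetric, and the volumes $v_j:=|E_j|$ minimize $\sum_jI(v_j)$ subject to $\sum_jv_j=m$.

By strict concavity, at most one $v_j$ lies in $(0,a)$. So $k<\infty$. Assume $k\ge2$; then $v_1\ge\dots\ge v_{k-1}\ge a$. Moving a little volume from level $j$ to level $i$ gives
\begin{equation}\label{exch}
I'_+(v_i)\ge I'_-(v_j)\qquad\text{for }i,j\le k,\ i\ne j,\ v_i<|\Om|.
\end{equation}
Since $I$ is convex on $[a,|\Om|]$ and strictly convex on $[b,|\Om|]$, it follows that
\begin{equation}\label{two}
v_j>v_i\ge a\quad\Longrightarrow\quad v_j\le b.
\end{equation}

Suppose first that $v_k\ge a$ and that d) fails. By \eqref{two}, all levels have the same volume $v$, and either $v>b$ or $v=a=b$. If $v=a=b<|\Om|$, then \eqref{exch} shows that $I$ has no corner at $v$. So Theorem~\ref{th_profile}(ii) applies and gives b).

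Suppose next that $v_k<a$, and let $i<k$. If $v_i\le b$ and $v_i<|\Om|$, concavity gives $I'_-(v_k)>I'_-(v_i)\ge I'_+(v_i)$, which contradicts \eqref{exch}. So $v_i>b$ or $v_i=|\Om|$. By \eqref{two}, $v_1=\dots=v_{k-1}=:v$. If $v<|\Om|$, then \eqref{exch} gives $I'_+(v_k)\ge I'(v)\ge I'_-(v_k)\ge I'_+(v_k)$. This is c).

The assertion on strictly convex domains is Proposition~\ref{prop_strict}.
\end{proof}

\section{The three-dimensional case}

In this section $n=3$. We call a norm \emph{regular} if $\p^*$ is smooth away from the origin and $R(\nu):=D^2\p^*(\nu)$ is positive definite on $\nu^\perp$. The anisotropic mean curvature of a surface with normal $\nu$ is then $H:=\tr(R(\nu)D\nu)$.

\subsection{Total mean curvature}

For the Euclidean norm the next lemma is due to Topping \cite[Theorem~1.4]{Top}, whose proof uses mean-convex hulls and Crofton's formula; see also \cite{Miu}. We argue instead on the sphere of normals. In the Euclidean setting, analysis on that sphere has also been used by Li and Li, as reported in \cite{MW}.

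\begin{lemma}\label{lm_top}
Let $\p$ be regular, and let $E\subset\R^3$ be a compact connected domain with boundary of class $C^1\cap W^{2,2}$. Then
\[
\int_{\partial E}|H|\,\p^*(\nu)\,d\HH^2\ge2\int h_E\,dS_W.
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $\partial E$ is smooth and generic for the family of height functions $x\cdot\nu$ (see \cite{IRRT}). This means the following. The number of critical points on $\partial E$ is bounded. Outside finitely many arcs and points of $\sset^2$, the height is a Morse function with distinct critical values. Across each arc, either two critical values cross, or a pair of critical points is born.

As $s$ decreases, the homotopy type of $E\cap\{x\cdot\nu\ge s\}$ changes only at critical points whose outer normal is $\nu$. A local maximum creates a component, a saddle attaches an arc, and a local minimum attaches a disc. Call a saddle \emph{merging} if its arc joins two different components, and set
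\[
\beta(\nu):=\sum_{x\text{ local maximum}}x\cdot\nu\ -\sum_{x\text{ merging saddle}}x\cdot\nu .
\]
Pair each merging saddle with the highest point of the lower of the two components it joins. As $E$ is connected, only the global maximum is left unpaired. Hence $\beta\ge h_E$.

The operator $\mathcal Lf:=\tr\big(\cof R\,(\nabla^2f+f\,\mathrm{Id})\big)$ on $\sset^2$ is symmetric, because $\cof R$ is divergence free. Also $\mathcal L\p^*\,d\nu=2\det R\,d\nu=2\,dS_W$. For a nondegenerate critical point $x(\nu)$, the critical value $c(\nu)=x(\nu)\cdot\nu$ has bounded gradient, given by the tangential part of $x(\nu)$. It satisfies $\nabla^2c+c\,\mathrm{Id}=(D\nu)^{-1}$, so that $\mathcal Lc=H/\det D\nu$ at $x(\nu)$. By the area formula for the Gauss map, the part of $\mathcal L\beta$ off the arcs satisfies
\begin{equation}\label{acpart}
\int\p^*\,|\mathcal L\beta|\,d\nu\le\int_{\partial E}|H|\,\p^*(\nu)\,d\HH^2.
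\end{equation}

We check that the arcs contribute nonpositive terms to $\mathcal L\beta$. At regular levels, the number of components is locally constant in $\nu$. So at a birth either the new pair consists of a maximum and a merging saddle, or neither point is counted. In both cases $\beta$ and $\nabla\beta$ are continuous across the arc.

At a crossing, for the same reason, the terms of $\beta$ can change only if two saddles cross and exactly one of them is merging. A saddle which is merging when it is the lower of the two is also merging when it is the higher. So either the same saddle is counted on both sides, or the higher one is. In the latter case $\beta$ is locally a smooth function minus the maximum of two smooth functions, and the singular part of $\mathcal L\beta$ is nonpositive.

The finitely many exceptional points contribute nothing, since $\nabla\beta$ is bounded. Therefore
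\[
2\int h_E\,dS_W\le\int\beta\,\mathcal L\p^*\,d\nu\le\int\p^*\,|\mathcal L\beta|\,d\nu,
\]
and \eqref{acpart} concludes the proof.
\end{proof}

\subsection{A problem without obstacle}

From now on the norm is again arbitrary. Let $\mu$ be a centered measure on $\sset^2$. For a bounded set $E$ of finite perimeter and positive volume, let $h_E$ be the support function of the closure of its density points. Put
\[
X(E):=\int h_E\,d\mu\ge0,\qquad\Theta(E):=\max_{k>0}\big(k^2P(E)+kX(E)-k^3|E|\big).
\]
The functional $\Theta$ is invariant under translations and dilations. The maximum is attained at a unique $k$. It is a smooth function of $(P,X,|E|)$, with gradient $(k^2,k,-k^3)$. When $k=1$ we have
\begin{equation}\label{poh}
3|E|=2P(E)+X(E),\qquad3\Theta(E)=P(E)+2X(E).
\end{equation}

Let $D_\mu$ be the convex body with area measure $S_W+\mu$, and let $C_\mu:=D_\mu+W$. This construction is modelled on Bonnet's correspondence between constant mean curvature and constant Gauss curvature. For any $K=K'+W$ one has
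\begin{equation}\label{bonnet}
\mu_K^1=S_K-2S(K,W)=S_{K'}-S_W,\qquad\int\p^*\,d\mu^1_K=P(K)-2\int h_K\,dS_W.
\end{equation}
In particular $\mu^1_{C_\mu}=\mu$. Integrating $h_{C_\mu}$ against this identity shows that $k=1$ for $C_\mu$.

\begin{proposition}\label{prop_dual}
One has $\Theta(E)\ge\Theta(C_\mu)$. Equality holds only if $E$ is homothetic to $C_\mu$, up to a null set.
\end{proposition}

\begin{proof}
It is enough to prove that every minimizer of $\Theta$ is homothetic to $C_\mu$. Indeed, if $\mu$ is not concentrated on a great circle, then $X$ controls the diameter, and a minimizer exists by the direct method with $|E|=1$. The inequality for general $\mu$ follows by applying this case to $\mu+\eps S_W$ and letting $\eps\to0$. A set realizing equality is then a minimizer.

So let $E$ be a minimizer, scaled so that $k=1$, and let $K$ be its closed convex hull.

{\sc Step 1.} We show that
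\begin{equation}\label{hull}
K=K'+W\qquad\text{with}\qquad S_{K'}\ge S_W+\mu.
\end{equation}
Every $F\subset K$ has $X(F)\le X(E)$. By minimality, $E$ is isoperimetric in $K$, and the profile of $K$ satisfies $I'_-(|E|)\le1$. Lemma~\ref{lm_iso} and Corollary~\ref{cor_kappa} give $\kappa(K)\le1$, so $K=K'+W$ by Lemma~\ref{lm_convex}.

Let $\psi\ge0$ be continuous. Since $X(E\cap K^{\eps\psi})\le X(E)-\eps\int\psi\,d\mu$, we obtain
\begin{align*}
\eps\int\psi\,d\mu&\le\F_1(E\cap K^{\eps\psi})-\F_1(E)+o(\eps)&&\text{by minimality}\\
&\le\F_1(K^{\eps\psi})-\F_1(E\cup K^{\eps\psi})+o(\eps)&&\text{by submodularity}\\
&\le\F_1(K^{\eps\psi})-\F_1(K)+o(\eps)&&\text{since }\kappa(K)\le1\\
&\le\eps\int\psi\,d\mu^1_K+o(\eps)&&\text{by Lemma~\ref{lm_cut}.}
\end{align*}
Thus $\mu^1_K\ge\mu$, and \eqref{hull} follows from \eqref{bonnet}.

{\sc Step 2.} We show that
\begin{equation}\label{per}
P(E)\ge2\int h_K\,dS_W+\int\p^*\,d\mu.
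\end{equation}
If $E=K$, this follows from Step~1 and \eqref{bonnet}. Otherwise $E$ is not convex, so its volume is at most the number $b$ associated with the domain $K$.

We regularize by a selection argument in the spirit of \cite{CL}. Take regular norms $\p_j$ with $|\p_j^*/\p^*-1|\le\eta_j^2$, where $\eta_j\downarrow0$. Let $P_j,W_j,\Theta_j$ be the corresponding objects, with the same $\mu$; then $\Theta_j=(1+O(\eta_j^2))\Theta$. Fix a ball containing $K$ in its interior, and minimize
\[
\Theta_j(F)+\eta_j|F\triangle E|
\]
among its subsets. Competitors at least as good as $E$ satisfy $|F\triangle E|=O(\eta_j)$. So a minimizer $E_j$ exists, $E_j\to E$ in measure, and $\Theta_j(E_j)\to\Theta(E)$.

Intersecting a competitor with $\conv E_j$ does not increase its perimeter and makes its $X$ at most $X(E_j)$. Hence
\[
P_j(E_j)\le P_j(F)+\Lambda|F\triangle E_j|
\]
for all $F\subset\R^3$ with $|F\triangle E_j|$ small, uniformly in $j$. By the density estimates, $E_j\to E$ in the Hausdorff distance, and so $E_j$ stays away from the boundary of the ball. It follows that $X(E_j)\to X(E)$ and $P_j(E_j)\to P(E)$, and the optimal dilation factors $k_j$ tend to $1$.

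In $\R^3$, almost minimizers of the perimeter associated with a regular norm have $C^{1,\alpha}$ boundary, with no singular points \cite{ASS,Bom}. The mean curvature $H$ of $\partial E_j$ is bounded by $\Lambda$, so $\partial E_j$ is of class $W^{2,p}$ for all $p<\infty$.

For large $j$ the set $E_j$ is connected. Otherwise, by the density estimates, it would split into two parts with volumes bounded below. Their limits would be subsets of $K$ with total volume $|E|$ and total perimeter at most $P(E)$. This contradicts \eqref{subadd} for the domain $K$.

Deforming $E_j$ along a vector field $\xi$ gives
\begin{multline*}
\int_{\partial E_j}(k_j^2H-k_j^3)\,\xi\cdot\nu\,d\HH^2+k_j\int\max\{\xi(x)\cdot\nu\colon x\in E_j,\ x\cdot\nu=h_{E_j}(\nu)\}\,d\mu(\nu)\\
\ge-\eta_j\int_{\partial E_j}|\xi\cdot\nu|\,d\HH^2 .
\end{multline*}
By approximation this holds for all continuous $\xi$. Fields supported away from $\partial(\conv E_j)$ show that $|k_j^2H-k_j^3|\le\eta_j$ a.e.\ there. On $\partial E_j\cap\partial(\conv E_j)$ we have $H\ge0$ a.e., because of the supporting planes. So $H\ge0$ a.e.\ on $\partial E_j$ for large $j$.

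Now choose $\xi=-\nabla\p_j^*(\nu)$ on $\partial E_j$, so that $\xi\cdot\nu=-\p_j^*(\nu)$. Lemma~\ref{lm_top} yields
\[
(k_j^3+\eta_j)P_j(E_j)\ge2k_j^2\int h_{E_j}\,dS_{W_j}+k_j\int\p_j^*\,d\mu,
\]
and \eqref{per} follows in the limit.

{\sc Step 3.} Write $D:=D_\mu$ and $C:=C_\mu$. By \eqref{bonnet}, $C$ satisfies \eqref{per} with equality. Hence \eqref{poh} gives
\[
3\big(\Theta(E)-\Theta(C)\big)\ge2\int(h_K-h_C)\,d(S_W+\mu)=2\Big(\int h_{K'}\,dS_D-3|D|\Big).
\]
Since $S_{K'}\ge S_D$, the set $K'$ has interior points. Placing the origin in $K'$ and using \eqref{mink}, we get
\[
3|K'|\ge\int h_{K'}\,dS_D\ge3|K'|^{1/3}|D|^{2/3}.
\]
Thus $|K'|\ge|D|$ and $\int h_{K'}\,dS_D\ge3|D|$. As $\Theta(E)\le\Theta(C)$, we must have $|K'|=|D|$ and equality in \eqref{mink}. So $K$ is a translate of $C$, and $X(E)=X(C)$. Now \eqref{poh} gives $P(E)=P(C)$ and $|E|=|C|=|K|$. Therefore $E=K$.
\end{proof}

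\subsection{Convexity of isoperimetric sets}

\begin{theorem}\label{th_3d}
Let $\Om\subset\R^3$ be bounded, open and convex, let $\p$ be any norm, and let $0<v<|\Om|$. Then the isoperimetric set of volume $v$ is convex and unique up to translations. It has the form $C=D+rW$, where $r>0$ and $D$ is a convex body with $S_D\ge r^2S_W$, with equality on the set of directions $\{h_C<h_{\bar\Om}\}$.

In particular, all levels of every minimizer of \eqref{varpb} are convex.
\end{theorem}

\begin{proof}
For a centered measure $\mu$, let $r_\mu>0$ be such that $\hat C_\mu:=r_\mu C_\mu$ has volume $v$. Set $f_\mu:=h_{\hat C_\mu}-h_{\bar\Om}$. Up to linear functions, $f_\mu$ depends continuously on $\mu$ in the uniform norm.

We first show that the centered measures with $\int f_\mu\,d\mu\ge0$ have bounded mass. Let $\Om'\subset\Om$ be a homothetic copy of $\Om$ of volume $v$. For such a measure, $X(\Om')\le X(\Om)\le X(\hat C_\mu)$, so Proposition~\ref{prop_dual} gives $P(\hat C_\mu)\le P(\Om')$. Convex bodies of fixed volume and bounded perimeter have bounded diameter. Thus the bodies $\hat C_\mu$ are precompact up to translations, and the measures $S_{r_\mu D_\mu}=r_\mu^2(S_W+\mu)$ are bounded.

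If the masses tended to infinity along a sequence, then $r_\mu\to0$. Along a subsequence, $\hat C_\mu$ and $r_\mu D_\mu$ would converge to the same body $C$ of volume $v$, with $r_\mu^2\mu\to S_C$. By \eqref{mink} we would get
\[
3v=\int h_C\,dS_C\ge\int h_{\bar\Om}\,dS_C\ge3|\Om|^{1/3}v^{2/3},
\]
which is false.

Choose $T$ larger than this bound, and let $\mathcal M$ be the weakly$^*$ compact convex set of centered measures of mass at most $T$. The function $(\mu,\mu')\mapsto\int f_\mu\,d(\mu'-\mu)$ is continuous in $\mu$, affine in $\mu'$, and zero on the diagonal. By Ky Fan's inequality \cite{Fan}, there is a $\mu\in\mathcal M$ such that
\[
\int f_\mu\,d\mu'\le\int f_\mu\,d\mu\qquad\text{for all }\mu'\in\mathcal M.
\]
The choice $\mu'=0$ shows that $\mu$ has mass less than $T$. The choices $\mu'=(1\pm\eps)\mu$ then give $\int f_\mu\,d\mu=0$.

Hence $\int f_\mu\,d\mu'\le0$ for all centered $\mu'$. By the Hahn--Banach theorem, $f_\mu$ lies below a linear function. This means that a translate $C$ of $\hat C_\mu$ is contained in $\bar\Om$. Moreover $X(C)=X(\Om)$, so $\mu$ is concentrated on $\{h_C=h_{\bar\Om}\}$.

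Let $E$ be any isoperimetric set of volume $v$. Then $P(E)\le P(C)$, $X(E)\le X(\Om)=X(C)$ and $|E|=|C|$. So $\Theta(E)\le\Theta(C)$, and by Proposition~\ref{prop_dual} the set $E$ is a translate of $C$. The stated form of $C$ follows with $r=r_\mu$ and $D$ a translate of $r_\mu D_\mu$.
\end{proof}

\section{An explicit example}

Let $\Om=(0,l_1)\times(0,l_2)\times(0,l_3)$ with $l_1\le l_2\le l_3$, and let $W=[-1,1]^3$. For $E\subset\Om$ of volume $v$, let $v/x_i$ be the area of its projection along the $i$-th axis. Then $P(E)\ge2v\sum_i1/x_i$ and $x_i\le l_i$. The Loomis--Whitney inequality gives $x_1x_2x_3\le v$.

Under these constraints the sum is least for $x_i=\min\{s,l_i\}$, where $s$ is fixed by $x_1x_2x_3=v$. The box with these sides attains the bound. Hence
\[
I(v)=\begin{cases}
6v^{2/3},&v\le l_1^3,\\
2v/l_1+4\sqrt{l_1v},&l_1^3\le v\le l_1l_2^2,\\
2l_1l_2+2v\,(1/l_1+1/l_2),&l_1l_2^2\le v\le|\Om|,
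\end{cases}
\]
so that $a=l_1l_2^2$ and $b=|\Om|$.

Write $m=(k-1)|\Om|+v$ with $0<v\le|\Om|$, and suppose that $k\ge2$. Since $I$ is concave, the minimal energy is $(k-1)I(|\Om|)+I(v)$.

If $l_1^3<v<a$, we are in case c) of Theorem~\ref{th_main}. The top layer is a box with sides $l_1,s,s$, where $s>l_1$. So, in contrast with the planar case, it need not be a Wulff ball.

If $a<v<|\Om|$, then any $k$ nested boxes with sides $l_1,l_2,s_j$, where $s_j\in[l_2,l_3]$, and with total volume $m$ form a minimizer. This is case d), and the $k$ levels can all be different. The exception in Theorem~\ref{th_main} is therefore necessary.

\end{document}
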